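\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\g{{\mathfrak g}}
\def\bd{\partial}
\def\tom{\tilde\omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Logarithmic bounds for hyperbolic Dehn surgery through cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hodgson and Kerckhoff showed that the Dehn filling along a slope of length $L$, on a cusp torus of area $A$, can be reached through hyperbolic cone-manifolds if $A\le (L/7.515)^2$. We show that $\log(2+A)\le cL^2/\log L$ is enough. This is optimal up to logarithmic factors in $L$: there are one-cusped examples with $L$ arbitrarily large and $\log A\le CL^2\log\log L$ in which the core is not isotopic to a geodesic. So no bound on length alone suffices, although such a bound does suffice to reach any fixed cone angle less than $2\pi$. We also give a normalized length criterion that is independent of the number of cusps.
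\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete, orientable, finite volume hyperbolic $3$-manifold with $k\ge1$ cusps. Choose disjoint embedded cusp neighborhoods, bounded by flat tori $T_i$, and a slope $\gamma_i$ on each. Let $L_i$ be the flat length of $\gamma_i$, $A_i$ the area of $T_i$, and $\hat L_i=L_i/\sqrt{A_i}$ the \emph{normalized length}. Denote the Dehn filled manifold by $X(\gamma)$ and the union of the cores of the added solid tori by $\Sigma$. By Thurston's Dehn surgery theorem \cite{Th}, for small $\alpha>0$ there is a hyperbolic cone-manifold structure $M_\alpha$ on $X(\gamma)$ with all cone angles along $\Sigma$ equal to $\alpha$, converging to $X$ as $\alpha\to0$. We say that \emph{the cone deformation reaches $\alpha_0$} if this family continues smoothly over $(0,\alpha_0]$. If it reaches $2\pi$, then $X(\gamma)$ is hyperbolic and $\Sigma$ is a geodesic link.

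The main theorem of Hodgson and Kerckhoff \cite{HK2} is that, for one cusp, the cone deformation reaches $2\pi$ when $\hat L\ge7.515$. Thus the area may grow like $L^2$. They suggested that the normalization is probably unnecessary, and that a long slope should be enough. In this paper we allow the area to grow almost exponentially in $L^2$, and we show that it cannot be allowed to grow much faster.

These results should be distinguished from those about hyperbolicity alone. The $6$-theorem of Agol \cite{Ag} and Lackenby \cite{La}, with Perelman's geometrization theorem, shows that $X(\gamma)$ is hyperbolic once all $L_i>6$. Lackenby and Meyerhoff \cite{LM} lowered the bound of $60$ exceptional slopes in \cite{HK2} to the optimal $10$. Neither result produces a cone deformation or shows that the core is geodesic. For those conclusions the standard hypothesis is still $\sum_i\hat L_i^{-2}<7.5832^{-2}$, from \cite{HK3}; it also underlies the effective bilipschitz estimates of Futer, Purcell and Schleimer \cite{FPS1}. (The multi-cusp bound of \cite{HK2} does not depend on $k$, but its proof loses track of the cores, as is explained in \cite{HK3}.) Bromberg \cite{Bro} drills long geodesics that have correspondingly large tubes. Hamenst\"adt and J\"ackel \cite{HJ} fill arbitrarily many cusps, provided they are sparsely distributed. Viaggi \cite{Vi} obtains volume estimates from unnormalized length.

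Here is an outline of the method. As in \cite{HK2}, the derivative of $M_\alpha$ is a harmonic form, and the task is to keep the tubes around $\Sigma$ apart. Instead of bounding the $L^2$ norm of this form, we bound it pointwise. We integrate the Weitzenb\"ock formula against the weight $e^{-2d(y,\cdot)}$, where $d$ is distance. Weights with exponent below $2$ are used in this way in \cite{HJ}, following Tian, and the rate $2$ appears in the inflexibility theorem of Brock and Bromberg \cite{BB}. At the exponent $2$ itself the formula controls only a unit ball about $y$, but that is enough when $y$ is a point where the form is largest. The result is a bound by the integral of $e^{-2d(y,\cdot)}$ over collars of the tubes.

Since balls grow like $e^{2r}$, each distance from $y$ contributes at most about $1/L^2$, and only about $\log A$ distances matter. This leads to our main result.

\begin{theorem}\label{log}
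There is a universal constant $C$ with the following property. Suppose that $L_i\ge L\ge2$ for all $i$, and that $A=\sum_iA_i$ satisfies
$$L^2\ \ge\ C\,\log L\,\log(2+A).$$
Then the cone deformation reaches $2\pi$, and the tube radius of $\Sigma$ in $M_\alpha$ is at least $\log(L/\alpha)$. In particular $\Sigma$ is geodesic in $X(\gamma)$.
\end{theorem}

Two distinct slopes on a torus of area $A$ cannot both be shorter than $\sqrt A$. Taking $L=\sqrt A$ gives:

\begin{corollary}
If $X$ has one cusp, and its maximal cusp area exceeds a universal constant, then the cone deformation reaches $2\pi$ for all slopes but at most one.
\end{corollary}

A cone angle less than $2\pi$, or a short loop in a tube, slows the growth of balls. The contributions of the different distances then have a bounded sum, and we obtain two further results.

\begin{theorem}\label{below}
For each $\alpha_0<2\pi$ there is a constant $L(\alpha_0)$ such that the cone deformation reaches $\alpha_0$ whenever all $L_i\ge L(\alpha_0)$.
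\end{theorem}

\begin{theorem}\label{many}
There is a universal constant $C$ such that, for any number of cusps, the cone deformation reaches $2\pi$ whenever $\Lambda=\min_i\hat L_i\ge C$. The $i$th core geodesic of $X(\gamma)$ then has length $2\pi\hat L_i^{-2}(1+O(\Lambda^{-2}))$, with a universal implied constant.
\end{theorem}

Theorem \ref{below} confirms the suggestion of Hodgson and Kerckhoff for every angle below $2\pi$. At $2\pi$ itself it is false.

\begin{theorem}\label{counter}
There is a universal constant $C$ such that, for every sufficiently large $L$, there is a one-cusped $X$ with an embedded cusp torus of area $A$ and a slope $\gamma$ of length at least $L$ on it, for which
$$\log A\ \le\ C\,L^2\log\log L$$
and the core is not geodesic in any hyperbolic metric on $X(\gamma)$. In particular the cone deformation does not reach $2\pi$.
\end{theorem}

So the threshold for $\log A$ is $L^{2+o(1)}$. We do not determine where it lies between $L^2/\log L$ and $L^2\log\log L$. We have also not computed the constants, so for slopes of moderate length the criteria of \cite{HK2,HK3} remain the ones to use.

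In Section \ref{point} we prove the pointwise estimate, and in Section \ref{count} we bound the integral that appears in it. Theorems \ref{log}, \ref{below} and \ref{many} are proved in Section \ref{tubes}. Section \ref{example}, which is independent of the others, contains the proof of Theorem \ref{counter}. We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Deformation models and pointwise bounds}\label{point}

In this section $M=M_\alpha$ with $0<\alpha\le2\pi$, and the family is parametrized by $t=\log\alpha$. Let $\ell_i$ be the length of the component $\Sigma_i$. The \emph{tube radius} $R$ is the largest $r$ for which the open tubes of radius $r$ about the $\Sigma_i$ are embedded and disjoint. In a tube the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,d\zeta^2$. When a component is fixed, $U(r)$ denotes its tube of radius $r$, and $T(r)$ the boundary torus, which has area $a(r)=\alpha\ell_i\sinh r\cosh r$.

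We first recall the Hodge theory of \cite{HK1}, as summarized in \cite[\S2]{HK2}. Let $E\cong TM\otimes\C$ be the flat bundle of infinitesimal isometries on $M-\Sigma$, with fiber $\g=sl_2\C$. Call an $E$-valued $1$-form \emph{harmonic} if it is closed and co-closed and equals $\eta+i*\!D\eta$, where $\eta$ is symmetric and traceless and $D^*D\eta=-\eta$. The derivative of $M_\alpha$ is represented by a harmonic form $\omega$, and in the $i$th tube
$$\omega=-\tfrac12\omega_m+z_i\omega_l+\omega_c,\qquad z_i\in\C .$$
All three terms are harmonic. The form $\omega_c$ is exact and in $L^2$. The form $\omega_l$ is bounded. In the orthonormal frame of the coordinates,
$$\Re\omega_m=\operatorname{diag}\Bigl(\frac{-1}{\sinh^2r\cosh^2r},\ \frac1{\sinh^2r},\ \frac{-1}{\cosh^2r}\Bigr),$$
and $|\omega_m|\lesssim e^{-2r}$ for $r\ge1$. The forms $\omega_m$ and $\omega_l$ change a peripheral complex length $\mathcal L$ at the rates $-2\mathcal L$ and $2\Re\mathcal L$. Hence
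\begin{equation}\label{dl}
\frac d{dt}\log(\ell_i/\alpha)=2\Re z_i .
\end{equation}

Let $j(\omega)=\Im\omega\wedge\Re\omega$, the real $2$-form obtained by taking the inner product of the vector parts, and let $j(\omega,\omega')$ be its symmetric polarization. The Cauchy--Schwarz inequality and the Weitzenb\"ock formula \cite[Lemma 2.3]{HK2} give
\begin{equation}\label{flux}
|j(\omega,\omega')|\le\tfrac12|\omega||\omega'|,\qquad dj(\omega)=-|\omega|^2\,d\!\vol\quad\text{for harmonic }\omega .
\end{equation}

Since $\alpha\le2\pi$, $M$ is an Alexandrov space of curvature at least $-1$, so the Toponogov, Bishop--Gromov and Laplacian comparison theorems hold \cite{BGP,KSh}. Put $v(y)=\vol B(y,1)$. Then
\begin{equation}\label{BG}
\vol B(y,\tfrac12)\gtrsim v(y),\quad \vol B(y,n)\lesssim e^{2n}v(y),\quad v(y')\lesssim e^{2d(y,y')}v(y).
\end{equation}

\begin{lemma}\label{mean}
If $d(y,\Sigma)\ge2$ and $\beta$ is harmonic on $B(y,1)$, then
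$|\beta(y)|^2\lesssim v(y)^{-1}\int_{B(y,1)}|\beta|^2$.
\end{lemma}

\begin{proof}
The exponential map at $y$ gives a local isometry from a ball $\tilde B(2)\subset\H^3$ to $M-\Sigma$. By elliptic regularity, $|\beta(y)|^2\lesssim\int_{\tilde B(1/2)}|\beta|^2$. If a point $y'$ has $n$ preimages in $\tilde B(\frac12)$, then by path lifting every point of $B(y',\frac12)$ has at least $n$ preimages in $\tilde B(1)$. So $n\lesssim1/v(y)$ by (\ref{BG}).
\end{proof}

A universal constant $d_0\ge2$ will be fixed in Section \ref{count}. Call radii $r_i\ge5$ \emph{admissible} if the tubes of radius $r_i+d_0+1$ about the $\Sigma_i$ are embedded and disjoint. Given such radii, let $W_i$ be the \emph{collar} $\{r_i\le r\le r_i+1\}$ in the $i$th tube, and set
$$Q=\sup_{d(y,\Sigma)\ge2}\ \frac1{v(y)}\sum_ie^{-2r_i}\int_{W_i}e^{-2d(y,x)}\,dx .$$
Taking $y$ in the middle of $W_i$ shows that $e^{-2r_i}\lesssim Q$. Let $\chi_i(r)$ be a cutoff function, equal to $1$ for $r\le r_i$ and to $0$ for $r\ge r_i+1$, with $|\chi_i'|\le2$. We remove the singular model by putting
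$$\tom=\omega+\tfrac12\sum_i\chi_i\omega_m .$$
This form is in $L^2$, and it is harmonic off the collars. Polarizing (\ref{flux}) gives
\begin{equation}\label{flux2}
dj(\tom)=-|\tom|^2\,d\!\vol+\sum_id\chi_i\wedge j(\tom,\omega_m).
\end{equation}

\begin{lemma}\label{stokes}
For every Lipschitz function $\varphi$ on $M$, $\int_{M-\Sigma}d\bigl(\varphi\,j(\tom)\bigr)=0$.
\end{lemma}

\begin{proof}
The integrand is in $L^1$, so it suffices to find, in each tube, radii $r\to0$ along which $\int_{T(r)}\varphi\,j(\tom)\to0$. Constants in this proof may depend on $M$ and $\varphi$. Since $\omega_c\in L^2$, there is a sequence $r\to0$ along which $\int_{T(r)}|\omega_c|^2=o(1/(r|\log r|))$.

Write $\omega_c=ds$. The flat connection differs from the metric one by a bounded algebraic term, so $\bigl|\bd_r|s|\bigr|\le|\omega_c|+O(|s|)$. Radial integration and Cauchy--Schwarz give $\int_{T(r)}|s|^2=O(r|\log r|)$. Also $\Re\omega_c=\nabla\Re s+O(|s|)$ and $D\Im\omega_c=O(|\omega_c|)$. Integrating by parts on $T(r)$, we get
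$$\int_{T(r)}\varphi\,j(\omega_c)=O\Bigl(\int_{T(r)}|s||\omega_c|\Bigr),$$
which tends to $0$ along our sequence. Near $\Sigma_i$ we have $\tom=z_i\omega_l+\omega_c$, so the other terms of $j(\tom)$ are $O(1+|\omega_c|)$. Their integrals also tend to $0$.
\end{proof}

We now come to the main estimate.

\begin{theorem}\label{key}
If $d(y,\Sigma)\ge2$, then $|\tom(y)|\lesssim Q$.
\end{theorem}

\begin{proof}
Let $S$ be the maximum of $|\tom|$ on the compact set $\{d(\cdot,\Sigma)\ge2\}$, attained at $y$. Take $\varphi=\min(1,e^{2-2d(y,\cdot)})$. Then $d\varphi=0$ on $B(y,1)$, and $|d\varphi|\le2\varphi$ elsewhere. By Lemma \ref{stokes}, (\ref{flux}) and (\ref{flux2}),
$$\int_M\varphi|\tom|^2\ \le\ \int_{M-B(y,1)}\varphi|\tom|^2+C\sum_ie^{-2r_i}\int_{W_i}\varphi|\tom| .$$
Therefore $\int_{B(y,1)}|\tom|^2\lesssim SQ\,v(y)$. If $B(y,1)$ misses the collars, $\tom$ is harmonic on it. If it meets $W_i$, then on this ball $\tom$ differs from the harmonic form $\omega$ by $O(e^{-2r_i})=O(Q)$. In either case Lemma \ref{mean} gives $S^2\lesssim SQ+Q^2$, so $S\lesssim Q$.
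\end{proof}

Next we convert this into control of the tubes. The number $2R$ is the length of a shortest geodesic arc meeting $\Sigma$ perpendicularly at both ends. Locally in $t$ it is the minimum of finitely many smooth functions, namely the distances between pairs of developed axes. So $R$ is locally Lipschitz.

\begin{proposition}\label{rates}
\begin{enumerate}
\item[(a)] For any admissible radii, $\bigl|\frac d{dt}\log(\ell_i/\alpha)\bigr|\lesssim Q$ for all $i$.
\item[(b)] If the $r_i$ are all equal, then $\bigl|\frac d{dt}(R+t)\bigr|\lesssim QR$ wherever the derivative exists.
\end{enumerate}
\end{proposition}

\begin{proof}
Work in the universal cover of a tube minus its core. Decompose $\g=\C e_0\oplus\C e_+\oplus\C e_-$ into eigenspaces for the translations along the axis, with $e_0$ the unit translation. Over $T(2)$ the three projections are uniformly bounded, and the norms of $e_0,e_\pm$ are constant multiples of $1,e^{\mp\zeta}$. Put $\omega'=\omega+\frac12\omega_m$. By Theorem \ref{key}, $|\omega'|\lesssim Q$ on $T(2)$. In case (b) this holds for all $2\le r\le R$, since $\omega'-\tom=O(e^{-2r_i})$.

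(a) The $e_0$-component of $\omega'$ is a closed $1$-form on $T(2)$ of size $O(Q)$. Its periods are the changes in complex length, so it is cohomologous to $2z_i\,d\zeta$. Averaging its value on $\bd_\zeta$ gives $|z_i|\lesssim Q$. Now apply (\ref{dl}).

(b) On the universal cover of $M-\Sigma$ write $\omega=ds$, where $s$ is a $\g$-valued function whose automorphy cocycle is the derivative of the holonomy. For a lifted tube, let $c\in\g$ be an infinitesimal motion of its axis. Under the stabilizer of the tube, $s-c$ has automorphy in $\C e_0$. Let $\nu(p)$ be the radial component at $p$ of the Killing field $s(p)-c$. A Killing field has constant component along any geodesic. Hence, if $p$ is the midpoint of a shortest arc, the derivative of the length of that arc is the sum of the values $\nu(p)$ for the two tubes that touch at $p$. It suffices to show that $\nu=-1+O(QR)$ at radius $R$.

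The vector field $-2\theta\bd_\theta-2\zeta\bd_\zeta+2\coth(2r)\bd_r$ has symmetrized covariant derivative $\Re\omega_m$. Its canonical lift $s_m$ is thus a primitive of $\omega_m$, with automorphy in $\C e_0$ and radial component $2\coth2r$. Put $s'=s-c+\frac12s_m$, so that $ds'=\omega'$.

The $e_\pm$-components of $s'$ are equivariant, hence bounded in norm over $T(2)$. So the coefficient of $e_\pm$ tends to $0$ as $\zeta\to\mp\infty$. Its $\zeta$-derivative is $O(Qe^{\pm\zeta})$, and integrating from $\mp\infty$ shows that these components have norm $O(Q)$ over $T(2)$. The $e_0$-component has no radial part. Along a radial geodesic, the radial part of $s'$ has derivative $\Re\omega'(\bd_r,\bd_r)=O(Q)$. Thus $\nu=-\coth2R+O(QR)$ at radius $R$. Finally $\coth2R-1\lesssim e^{-2r_i}\lesssim Q$.
\end{proof}

\section{A volume comparison argument}\label{count}

In this section we estimate $Q$. Fix admissible radii. For a union $W$ of collars, put
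$$I(W)=\sup_{d(y,\Sigma)\ge2}\ \frac1{v(y)}\int_We^{-2d(y,x)}\,dx .$$
Call $W_i$ \emph{thin} if the flat torus $T(r_i+d_0)$ has systole at most $1$, and \emph{thick} otherwise. The constant $d_0$ is chosen in Lemma \ref{thin}.

\begin{lemma}\label{thick}
If $W$ is a union of thick collars, then $I(W)\lesssim\log(2+\vol W)$.
\end{lemma}

\begin{proof}
We have $v\gtrsim1$ on $W$. Let $n_0=\lfloor d(y,W)\rfloor$. By (\ref{BG}), $v(y)\gtrsim e^{-2n_0}$, and
$$\frac1{v(y)}\int_We^{-2d(y,x)}dx\lesssim\sum_{n\ge n_0}\frac{e^{-2n}\vol(W\cap B(y,n+1))}{v(y)}\lesssim\sum_{n\ge n_0}\min\bigl(1,e^{-2(n-n_0)}\vol W\bigr).$$
The last sum is $O(\log(2+\vol W))$.
\end{proof}

To remove the logarithm we use the Laplacian. Fix a smooth non-increasing function $G$, constant near $0$ and equal to $\coth r-1$ for $r\ge1$. Given $y$ with $d(y,\Sigma)\ge2$, let $F=G(d(y,\cdot))\asymp e^{-2d(y,\cdot)}$. The function $\log F$ is uniformly Lipschitz. Since $G''+2G'\coth r=0$ for $r\ge1$, Laplacian comparison shows that $\Delta F$ is a measure which is non-negative off $B(y,1)$, and is at least $-C\,d\!\vol$ on that ball. Its total integral is zero, so
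\begin{equation}\label{mass}
|\Delta F|(M)\lesssim v(y).
\end{equation}
In a given tube, let $\bar F(r)$ be the mean of $F$ over $T(r)$. For $0<\rho<\rho'$, testing $\Delta F$ against the function $\int_{\max(r,\rho)}^{\rho'}a^{-1}$ on $U(\rho')$ gives
\begin{equation}\label{growth}
|\bar F(\rho')-\bar F(\rho)|\le|\Delta F|(U(\rho'))\int_\rho^{\rho'}\frac{dr}{a(r)} .
\end{equation}
So a tube in which $\bar F$ grows by a definite factor must carry its share of the mass (\ref{mass}).

\begin{lemma}\label{thin}
There is a universal choice of $d_0$ for which $I(W)\lesssim1$ for every union $W$ of thin collars.
\end{lemma}

\begin{proof}
Until $d_0$ is chosen, all constants are independent of it. Fix a thin collar, put $U=U(r_i+d_0)$, and let $d_U$ be the path metric of $U$. Let $b(r)$ be the area of a metric disk of radius $1$ in the flat torus $T(r)$. If $y\in T(r)\subset U$ with $r\ge1$, then $v(y)\gtrsim b(r)$.

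A flat torus of systole $\sigma$ and area $\sigma h$ has $b\asymp\min(1,\sigma)\min(1,h)$. For $1\le r\le r'$, radial projection $T(r')\to T(r)$ scales lengths by $e^{r-r'}$, up to a bounded factor. Hence $b(r)\lesssim b(r')$, and thinness gives
\begin{equation}\label{gain}
b(r_i)\lesssim e^{-d_0}\,b(r_i+d_0).
\end{equation}

For $x\in T(r)$ and $w\in T(r')$ with $r,r'\ge1$, the distance in $U$ is given by
$$\cosh d_U=\cosh(r-r')+(\cosh\zeta-1)\cosh r\cosh r'+(1-\cos\theta)\sinh r\sinh r',$$
where $(\theta,\zeta)$ is the difference of coordinates of suitable lifts and $|\theta|\le\pi$. Thus $e^{-2d_U}\lesssim e^{-2|r-r'|}(1+\lambda)^{-4}$, where $\lambda$ is the flat distance between the projections of $x$ and $w$ to $T(\min(r,r'))$. Integrating,
\begin{equation}\label{kernel}
\int_{T(r)}e^{-2d_U(w,x)}\,dx\lesssim
\begin{cases}e^{-2(r'-r)}\,b(r),& r\le r',\\ b(r'),& r\ge r'.\end{cases}
\end{equation}

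Now let $r'=r_i+d_0$ and $x\in T(r_i)$. A minimal geodesic from $y$ to $x$ either stays in $U$, or enters $U$ for the last time at some $w\in T(r')$. In the second case $F(x)\asymp F(w)e^{-2d_U(w,x)}$, and the right side varies by a bounded factor as $w$ moves in a unit disk. Therefore
$$F(x)\lesssim \mathbf 1_{y\in U}\,e^{-2d_U(y,x)}+\frac1{b(r')}\int_{T(r')}F(w)e^{-2d_U(w,x)}\,dw .$$
Integrate over $x$, using (\ref{gain}), (\ref{kernel}) and $a(r')\asymp e^{2d_0}a(r_i)$. This gives
$$\bar F(r_i)\le Ce^{-d_0}\bar F(r')+C\,\mathbf 1_{y\in U}\,v(y)/a(r_i).$$
Fix $d_0\ge2$ so that $Ce^{-d_0}\le\frac12$. Then (\ref{growth}) yields
$$\int_{W_i}F\lesssim a(r_i)\bar F(r_i)\lesssim|\Delta F|(U)+\mathbf 1_{y\in U}\,v(y).$$
The tubes are disjoint, so we can sum over $i$ and apply (\ref{mass}).
\end{proof}

\begin{lemma}\label{cone}
If $\alpha\le\alpha_0<2\pi$ and all $r_i=5$, then $I(\bigcup_iW_i)\le C(\alpha_0)$.
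\end{lemma}

\begin{proof}
Fix $i$. For $x\in\Sigma_i$ put $d=d(x,y)\ge2$, choose a minimal geodesic from $x$ to $y$, and let $\beta(x)$ be its angle with $\Sigma_i$. Suppose $w$ is joined to $x$ by a minimal geodesic of length $\rho\le1$ making angle $\psi$ with the chosen one. Toponogov's theorem and Taylor expansion in $\H^3$ give
\begin{equation}\label{hinge}
F(w)\ge G(d)+\rho|G'(d)|\cos\psi+\tfrac12\rho^2|G'(d)|\coth d\,(3\cos^2\psi-1)-C\rho^3G(d).
\end{equation}
Apply this in the two directions along $\Sigma_i$, add, integrate over $\Sigma_i$, and let $\rho\to0$. We find that $\int_{\Sigma_i}|G'|\coth d\,(2-3\sin^2\beta)\le0$. Since $|G'|\asymp G$ for $d\ge2$, it follows that $\int_{\Sigma_i}F\sin\beta\gtrsim\int_{\Sigma_i}F$.

For the normal directions, $\cos\psi=\sin\beta\cos\theta$ with $|\theta|\le\alpha/2$. The mean of $\cos\theta$ is at least $\kappa=\sin(\alpha_0/2)/(\alpha_0/2)>0$. Averaging (\ref{hinge}) gives
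$$\bar F(\rho)\ge(1+c\kappa\rho-C\rho^2)\bar F(0).$$
Also $\bar F(\rho_0)\le(1+C\rho_0)\bar F(0)$. Take $\rho$ to be a small multiple of $\kappa$, and then $\rho_0$ a small multiple of $\kappa^2$. We get $\bar F(\rho)-\bar F(\rho_0)\gtrsim\kappa^2\bar F(0)$. By (\ref{growth}),
$$\int_{W_i}F\lesssim\alpha\ell_i\bar F(0)\le C(\alpha_0)\,|\Delta F|(U(1)).$$
Sum over $i$ and apply (\ref{mass}).
\end{proof}

\section{Keeping the tubes apart}\label{tubes}

We now prove Theorems \ref{log}, \ref{below} and \ref{many}. Two results of Hodgson and Kerckhoff reduce them to a lower bound on $R$. First, cone structures with angles at most $2\pi$ are locally parametrized by their cone angles \cite[Theorem 4.8]{HK1}. Second, a path of closed cone-manifolds with convergent cone angles, bounded volume and tube radius bounded below converges to a cone structure on the same pair \cite[Theorem 1.2]{HK2}. The volume decreases with $\alpha$ by the Schl\"afli formula. So the deformation continues, up to angle $2\pi$, as long as $R$ stays bounded below.

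Put $\mu=R+t=R+\log\alpha$, and suppose all $L_i\ge L$. As $\alpha\to0$ the tubes converge to the cusps (see \cite[\S5]{HK2}), and the meridian of $T(r)$ has length $\alpha\sinh r$. Hence
\begin{equation}\label{initial}
\ell_i/\alpha\to\hat L_i^{-2},\qquad\liminf\mu\ge\log2L .
\end{equation}

Suppose that on an interval $(0,\alpha_1]\subset(0,2\pi]$ we can choose, for each $\alpha$, equal admissible radii with $Q\le\Theta\alpha^2$. Proposition \ref{rates}(b) gives $d\mu/dt\ge-C\Theta e^{2t}(\mu+|t|)$. Both $e^{2t}$ and $|t|e^{2t}$ are integrable on $(-\infty,\log2\pi]$. So on this interval Gronwall's inequality and Proposition \ref{rates}(a) give
\begin{equation}\label{gronwall}
\mu\ge e^{-C\Theta}\log2L-C\Theta,\qquad\bigl|\log(\hat L_i^2\ell_i/\alpha)\bigr|\le C\Theta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{log}]
If the constant in the hypothesis is large, then so is $L$. Consider the largest initial interval of angles on which
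\begin{equation}\label{boot}
\mu\ge\log L\quad\text{and}\quad\ell_i/\alpha\le2\hat L_i^{-2}\ \text{ for all }i .
\end{equation}
It is non-empty by (\ref{initial}). On it, the radii $r_i=\log(L/\alpha)-d_0-2$ are admissible, and $e^{-2r_i}\asymp\alpha^2/L^2$. The collars have total volume
$$\lesssim L^2\sum_i\ell_i/\alpha\le2L^2\sum_iA_i/L_i^2\le2A .$$
Apply Lemma \ref{thick} to the thick collars and Lemma \ref{thin} to the thin ones. This gives $Q\le\Theta\alpha^2$ with $\Theta\asymp L^{-2}\log(2+A)$. By hypothesis $\Theta\log L$ is as small as we wish. Then (\ref{gronwall}) gives $\mu\ge\log L+\frac12$ and $\ell_i/\alpha\le\frac32\hat L_i^{-2}$, which improves strictly on (\ref{boot}). So (\ref{boot}) persists up to $\alpha=2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{below}]
Consider the largest initial interval of angles $\alpha\le\alpha_0$ on which $\mu\ge d_0+8$. If $\alpha\sinh(d_0+5)\le1$, define $r_i$ by $\alpha\sinh(r_i+d_0)=1$. These radii are admissible, and every collar is thin because of its meridian. Lemma \ref{thin} gives $Q\lesssim\alpha^2$. For larger $\alpha$ the radii $r_i=5$ are admissible, and Lemma \ref{cone} gives $Q\le C(\alpha_0)$. So $Q\le\Theta\alpha^2$ throughout, with $\Theta$ depending only on $\alpha_0$. If $L$ is large in terms of $\Theta$, then (\ref{gronwall}) gives $\mu\ge d_0+9$. The interval is therefore all of $(0,\alpha_0]$.
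\end{proof}

For the last theorem we need tubes of different radii. The next lemma is a crude form of the packing estimates of \cite[\S4]{HK2} and \cite{FPS1}.

\begin{lemma}\label{pack}
There is a universal $a_0\in(0,\frac12]$ with the following property. Let $\rho_i$ be the radius at which the $i$th tube has boundary area $a_0$. If $R>2$, the tubes of radii $\max(2,\rho_i)$ are embedded and disjoint.
\end{lemma}

\begin{proof}
Define these radii using an area $a$ in place of $a_0$, and increase $a$ from $0$ until two tubes, possibly the same one, first touch. The larger of the two has radius greater than $2$, so its boundary has area $a$. In the universal cover of $M-\Sigma$, let a lift $\tilde U$ of it touch another lifted tube $\tilde U'$ at $q$. Let $B\subset\tilde U'$ be the ball of radius $\frac12$ tangent to $\bd\tilde U'$ at $q$.

The stabilizers of $\tilde U$ and $\tilde U'$ intersect trivially, since $M-\Sigma$ is homeomorphic to $X$. So each non-trivial element stabilizing $\tilde U$ moves $B$ off itself, and moves its center by at least $1$. Pushing a path in $\bd\tilde U$ outward by $\frac12$ multiplies its length by a bounded factor. Hence the boundary torus has systole $\gtrsim1$, and $a\gtrsim1$.
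\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Consider the largest initial interval on which $R\ge3$ and $\ell_i/\alpha\le2\hat L_i^{-2}$ for all $i$. There $\alpha\ell_i\le2\alpha^2/\Lambda^2$. If $\Lambda$ is large, the radii of Lemma \ref{pack} satisfy $\rho_i\ge d_0+6$, and so $R\ge6$. The radii $r_i=\rho_i-d_0-1$ are admissible. Every collar is thin, since a flat torus of area at most $\frac12$ has systole less than $1$. By Lemma \ref{thin}, $Q\lesssim\max_ie^{-2r_i}\lesssim\alpha^2/\Lambda^2$. Proposition \ref{rates}(a) and (\ref{initial}) now give $|\log(\hat L_i^2\ell_i/\alpha)|\lesssim\Lambda^{-2}$. Both conditions are strictly improved, so they persist up to $2\pi$. Setting $\alpha=2\pi$ gives the length estimate.
\end{proof}

\section{Long slopes with non-geodesic cores}\label{example}

This section is devoted to Theorem \ref{counter}. Take $L$ to be a large integer. We build a Kleinian group from many parabolics, all of which become meridians of one cusp. Each generation of parabolics changes the conformal boundary by about $1/L^2$, and these changes accumulate, as in the hierarchical constructions of composite materials \cite{Mi}. After filling, two strands of the core are tangled in a way that is impossible for geodesics.

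\subsection{Packing parabolics}

We use the upper half-space model. Given $p\in\C$, $|e|=1$ and $\rho>0$, the \emph{hook} $(p,e,\rho)$ is the pair of closed disks of radius $\rho$ centered at $p\pm\rho e$. In the coordinate $\xi=\rho e/(z-p)$ these are the half-planes $\pm\Re\xi\ge\frac12$. The parabolic $\xi\mapsto\xi-1$ takes one boundary circle to the other. On that circle it agrees with the Euclidean reflection in the line through $p$ perpendicular to $e$. Its translation length is $L$ on the horosphere at $p$ of Euclidean diameter $L\rho$.

The \emph{body} of the hook is the union of the corresponding horoball and the half-balls over the two disks. Its \emph{cell} is the half-ball of radius $2L\rho$ about $p$. Both are taken closed in $\C\times[0,\infty)$. An ordered family of hooks is \emph{separated} if each cell is disjoint from the bodies of all earlier hooks.

\begin{lemma}\label{hooks}
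Let $\Delta$ be a right isosceles triangle with legs of length $1$, let $|e|=1$, and let $0<\epsilon<\frac12$. There is a separated family of hooks with direction $e$, whose cells lie over the interior of $\Delta$ and whose disks cover all but a fraction $\epsilon$ of $\Delta$. The number of hooks and the reciprocals of their radii are at most $\epsilon^{-CL^2}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a large universal constant. Generation $m\ge1$ will consist of $n_m$ hooks whose cells have radius $H_m=\lambda^{-m}$. Let $a_m$ be the area of the part of $\Delta$ not covered by earlier generations. Call a point of this part \emph{good} if the cell centered there lies over the interior of $\Delta$ and misses all earlier bodies. As centers choose a maximal set of good points at mutual distances greater than $2H_m$. Then $\pi n_mH_m^2\le a_m$. The new disks have total area $\pi n_mH_m^2/2L^2$, so $a_{m+1}\ge a_m/2$.

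The boundary of $\Delta$ spoils an area $O(H_m)$. A hook of generation $i<m$ spoils an area $O(H_iH_m)$. Indeed, a point it spoils is either within $H_m$ of one of its two circles or, if the cell meets its horoball, within $(H_iH_m+H_m^2)^{1/2}$ of its center. So the total spoiled area is
$$\lesssim\lambda^{-m}+\sum_{i<m}a_i\lambda^{i-m}\lesssim a_m\sum_{q\ge1}(2/\lambda)^q .$$
This is at most $a_m/2$ when $\lambda$ is large. Maximality then gives $4\pi n_mH_m^2\ge a_m/2$, so $a_{m+1}\le(1-1/16L^2)a_m$. Stop after $\lceil16L^2\log(1/\epsilon)\rceil$ generations.
\end{proof}

\subsection{A function of small energy}\label{energy}

Begin with the two hooks $(0,1,1)$ and $(4L,1,1)$. Remove their open disks from $\hat\C$, split each point of tangency in two, and glue the circles by the parabolics. The result is a sphere $Z$ with four marked points. Let $\sigma$ be the circle $\{\Re z=2L\}\cup\{\infty\}$, which separates the two hooks.

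For $L=5$, fix disjoint closed disks $E_0,E_1\subset Z$, each with two marked points in its interior, such that $\infty\in E_0$ and
\begin{equation}\label{four}
i(\sigma,\bd E_0)\ge4 .
\end{equation}
Here $i$ is geometric intersection number in the complement of the marked points. Fix also a smooth function $u$ on $Z$, equal to $0$ near $E_0$ and to $1$ near $E_1$.

Transport these data to a general $L$ by the following homeomorphism of the plane. It is a translation within distance $3$ of each of the two centers $0$ and $20$, and multiplication by $L/5$ beyond distance $5$ from them. In between it is radial, and linear in the logarithm of the radius. Then $u$ is constant on neighborhoods of $E_0$ and $E_1$ of definite size, $\nabla u$ is supported in $|z|\lesssim L$, and
$$|\nabla u|\lesssim\bigl(1+\operatorname{dist}(z,\{0,4L\})\bigr)^{-1}.$$
So the energy $\int|\nabla u|^2$ is $O(\log L)$.

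Divide the plane into the squares of the standard grid of mesh $s=L^{-2}$, and cut each along a diagonal. Replace $u$ by its piecewise linear interpolation at distance more than $4s$ from the four disks. Leave it unchanged within $2s$ of them, and use a cutoff function in between. The properties just listed are preserved. Call a triangle \emph{active} if it is more than $4s$ from the disks and $u$ is not constant on it. There are $O(L^6)$ active triangles, and the energy outside them is $O(s)$. They miss $E_0\cup E_1$, and their interiors miss $\sigma$. They lie at a definite distance $c$ from $0$ and $4L$. Over them the two initial horoballs have height at least $c^2/L>s$.

In each active triangle insert a scaled copy of the family from Lemma \ref{hooks}, with $\epsilon=(\log L)^{-2}$ and with $e$ perpendicular to $\nabla u$. Together with the two initial hooks, this gives a separated family of $n$ hooks. By the choice of $e$, the function $u$ is invariant under each new gluing. Its energy outside all the disks is $O(\epsilon\log L+s)$.

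Let $r$ be $\epsilon$ times the smallest radius of a hook. Then
\begin{equation}\label{size}
\log n+\log(1/r)\lesssim L^2\log\log L .
\end{equation}
By separation, the half-balls of radius $2r$ about the centers are disjoint from each other and from the bodies of the other hooks. Near each new center $p$, replace $u$ by $u(p)+\chi(|z-p|/r)(u-u(p))$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. This respects the gluings and adds energy $O(\epsilon^2\log L)$.

Finally, give each hook two \emph{end disks}, of radius $r/2$ and centered at $p\pm ire/2$. In the coordinate $\xi$ they are the half-planes $|\Im\xi|\ge\rho/r$. Remove all disks and end disks from $\hat\C$, and glue by the parabolics. We obtain a Riemann surface $Z'$, which is a sphere with $2n$ holes. The function $u$ is Lipschitz on $Z'$ and constant on each boundary circle. It equals $0$ on $E_0$ and $1$ on $E_1$, and
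\begin{equation}\label{small}
\int_{Z'}|\nabla u|^2\lesssim1/\log L .
\end{equation}

\subsection{An example of infinite volume}

Let $P\subset\H^3$ be the polyhedron outside the half-balls over all the disks and end disks. At the center of a hook, $P$ has an ideal vertex whose link is the rectangle $|\Re\xi|\le\frac12$, $|\Im\xi|\le\rho/r$. Pair the faces $\Re\xi=\pm\frac12$ by the parabolic. Order the hooks cyclically, and pair the upper end face of each with the lower end face of the next, by an imaginary translation in their $\xi$-coordinates.

Each edge cycle consists of four right angles, and the pairings match the chosen horospheres. By Poincar\'e's polyhedron theorem we obtain a complete, orientable, geometrically finite manifold $Y$. Its conformal boundary $S$ is the closed surface obtained by gluing the boundary circles of $Z'$ in pairs. It has one cusp, of rank two. Because the family is separated, the horospheres form an embedded cusp torus. This torus has area at most $2nL^2/r$, and the parabolics define a slope $\gamma$ on it of length $L$.

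To describe the filling, add to $P$ its boundary at infinity, and replace each ideal vertex by an arc parametrized by $\Im\xi$. Gluing by the parabolics alone then yields a $3$-ball $B$ containing $n$ arcs. Indeed, a single hook yields $D^2\times I$, so each further hook replaces a half-ball by another ball. Pairing the end faces turns $B$ into a handlebody $V$ with boundary $S$, and joins the arcs into a knot $K$. We have $Y=\operatorname{int}V-K$, and $\gamma$ is the meridian of $K$. The vertical half-plane over $\sigma$ gives a disk in $B$ that separates the arcs of the two initial hooks.

By Koebe's retrosection theorem, $\operatorname{int}V$ has a Schottky structure $N$ with conformal boundary $S$.

\begin{proposition}\label{tangle}
Let $L$ be large, and identify $N$ with a hyperbolic manifold $N'$ by a $2$-bilipschitz diffeomorphism. In the universal cover $\H^3$ of $N'$, no homeomorphism at bounded distance from the identity takes all lifts of $K$ to geodesics.
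\end{proposition}

\begin{proof}
The universal cover of $V$ is a tree of copies of $B$. Fix one copy, and let $K_1,K_2$ be the lifts of $K$ through its two initial arcs. Each meets this copy only in that arc. So $\sigma$ bounds a disk disjoint from $K_1\cup K_2$ that separates them.

For the structure $N$, the surface $Z'$ lies conformally in $\hat\C$, as a fundamental domain with $2n$ holes. The four endpoints of $K_1$ and $K_2$ lie in the four holes of the initial hooks, one in each. Add these holes to $E_0$ and $E_1$. All other holes lie within the active triangles, each of which is still a disk after gluing and capping its holes. So (\ref{four}) holds in the complement of the four endpoints.

Extend $u$ by constants over the holes. By (\ref{small}), the annulus between $E_0$ and $E_1$ has modulus $\gtrsim\log L$. Passing to $N'$ changes the picture by a uniformly quasiconformal map, so the modulus is still large. An annulus of large modulus contains an essential round circle. Hence, for $N'$, the curve $\bd E_0$ is isotopic to a round circle in the complement of the four endpoints.

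Suppose there were a homeomorphism as in the statement. It extends by the identity over the sphere at infinity. So $\sigma$ bounds a disk in the complement of two disjoint geodesics with these four endpoints. The boundary of a plane separating the two geodesics also bounds such a disk. The geodesics form a trivial two-string tangle. On the boundary of such a tangle, only one essential simple closed curve is null-homotopic in the complement, up to isotopy; this is seen in the double branched cover, which is a solid torus. So $\sigma$ too is isotopic to a round circle. Two distinct round circles meet in at most two points, and this contradicts (\ref{four}).
\end{proof}

\subsection{Passing to finite volume}

Now fix $L$. We need two results from the literature.

The first is the theorem of Brooks \cite{Brk}; see also \cite{FPS2,FuPS}. A geometrically finite manifold with compact conformal boundary has arbitrarily small quasiconformal deformations whose conformal boundaries carry arbitrarily fine circle packings with triangular interstices. Remove the half-spaces bounded by the circles and by their dual circles, and double along the two families of faces in turn. The result is an orientable manifold of finite volume. Apply this to $Y$, and then fill along very long slopes every cusp except one copy of the original. We obtain one-cusped, finite volume manifolds $X_m$ converging geometrically to $Y$, smoothly on compact sets, with the cusp converging to that of $Y$.

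The second is a special case of \cite[Theorem 2]{HJ}, which extends a theorem of Tian. (Take $\delta=\frac12$ and $b=\frac54$ in that theorem.)

\begin{theorem}[Hamenst\"adt--J\"ackel]\label{HJ}
For every $\epsilon'>0$ there is $\epsilon>0$ with the following property. Let $(M,g)$ be a closed orientable $3$-manifold that is hyperbolic outside a set on which the injectivity radius is at least $1$. Suppose that $|\sec+1|\le\epsilon$, $|\nabla\Ric|\le1$ and $\int_M|\Ric+2g|^2\le\epsilon^2$. Then $M$ has a hyperbolic metric within $\epsilon'$ of $g$ in the $C^2$ norm.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{counter}]
The infinite volume ends of $Y$ and $N$ are both of the form $S\times(t_0,\infty)$, with metric
$$dt^2+e^{2t}h+h_1+e^{-2t}h_2 .$$
Here $h$ is the Poincar\'e metric of $S$, and only the tensors $h_1,h_2$ depend on the manifold \cite{KrS}. On $S\times[t,t+1]$ the two metrics therefore differ by $O(e^{-2t})$, with all derivatives. This region has volume $O(e^{2t})$, and its injectivity radius tends to infinity with $t$. Let $Y_t$ and $N_t$ be the parts of $Y$ and $N$ inside level $t$.

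Given $t$, choose $m$ so large that $Y_{t+10}$ embeds in $X_m$, with metric error at most $e^{-2t}$ in $C^3$ outside the cusp. Replacing $Y_t$ by $N_t$ produces the closed manifold $M=X_m(\gamma)$, with core $K$. Interpolate between the metrics on $S\times[t,t+1]$. The resulting metric $g$ is hyperbolic elsewhere, and $|\sec+1|$, $|\nabla\Ric|$ and $\int|\Ric+2g|^2$ are all $O(e^{-2t})$. By Theorem \ref{HJ}, $M$ has a hyperbolic metric whose $C^2$ distance from $g$ tends to $0$ as $t\to\infty$.

Fix $t_1$ so that $N_{t_1}$ contains $K$ and has strictly convex boundary. For large $t$, its boundary is still strictly convex in the hyperbolic metric of $M$. So $N_{t_1}$ is $\pi_1$-injective, and the corresponding cover $N'$ of $M$ is obtained from it by attaching the outward normal rays. The induced metric and second fundamental form of the boundary converge to those in $N$. Hence, for large $t$, extending along normal rays gives a $2$-bilipschitz diffeomorphism $N\to N'$.

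Suppose $K$ were geodesic in some hyperbolic metric on $M$. By Mostow rigidity, a diffeomorphism homotopic to the identity would take $K$ to a geodesic of the metric just constructed. It would have a lift to $\H^3$ at bounded distance from the identity, contrary to Proposition \ref{tangle}.

For large $m$, the manifold $X=X_m$ has an embedded cusp torus on which $\gamma$ has length at least $L-1$ and whose area is at most $3nL^2/r$. By (\ref{size}), $\log A\lesssim L^2\log\log L$. Replacing $L$ by $\lceil L\rceil+1$ completes the proof.
\end{proof}

\end{document}
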